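\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{quest}[theo]{Question}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\B{\mathbb B}
\def\H{\mathcal H}
\def\M{\mathcal M}
\def\G{\mathcal G}
\def\U{\mathcal U}
\def\id{\operatorname{id}}
\def\Rb{\overline{\R}{}^n}

\title{Painlev\'e's theorem for quasiregular mappings\\ of small dilatation in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For bounded $K$-quasiregular mappings of $\R^n$, the conjecture of Iwaniec and Martin predicts removability up to dimension $\frac{n}{K+1}\leq\frac n2$. We show that when $n\geq3$ and $K\leq K_0(n)$, the critical dimension is in fact $n-1$. Every closed set of zero $(n-1)$-dimensional measure is then removable, and even unbounded mappings extend, possibly with poles. The same holds for purely unrectifiable sets of finite $(n-1)$-dimensional measure.

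Both results follow from an extension of Reshetnyak's stability estimate for Liouville's theorem to the complement of an arbitrary compact set of small $(n-1)$-dimensional content.
\end{abstract}

\section{Introduction}

A continuous mapping $f:\Omega\to\R^n$ on an open set $\Omega\subset\R^n$ is {\it $K$-quasiregular} if $f\in W^{1,n}_{loc}(\Omega)$ and
\begin{equation}\label{dist}
|Df(x)|^n\leq K\,J_f(x)\qquad\text{for a.e. }x\in\Omega .
\end{equation}
A mapping into $\Rb=\R^n\cup\{\infty\}$ is {\it $K$-quasimeromorphic} if locally it becomes $K$-quasiregular after composition with a M\"obius transformation. A compact set $E$ is {\it removable for bounded $K$-quasiregular mappings} if, for every open $\Omega\supset E$, each such mapping of $\Omega\setminus E$ extends quasiregularly to $\Omega$. Write $d(n,K)$ for the infimum of the Hausdorff dimensions of the non-removable compact sets.

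By Painlev\'e's theorem, sets of zero length are removable for bounded analytic functions. In the plane the critical dimension starts to decrease as soon as $K>1$: Astala \cite{A} proved that $d(2,K)=\frac2{K+1}$. In higher dimensions, Iwaniec and Martin \cite{IM} and Iwaniec \cite{I} showed that $d(n,K)>0$, and Rickman \cite{Ri2} showed that $d(3,K)\to0$ as $K\to\infty$. Iwaniec and Martin conjectured that sets of zero $\frac n{K+1}$-dimensional measure are always removable. The sharp Sobolev theory behind this conjecture has recently been announced in even dimensions \cite{Ag}.

Here we ask what the true value of $d(n,K)$ is when $n\geq3$ and $K$ is close to $1$. The conjectured exponent never exceeds $n/2$, and this is also the limit of the approach through weakly quasiregular mappings. Below the Sobolev exponent $n/2$ such mappings need not be quasiregular, even when $K=1$ and they are bounded and continuous \cite{IM}, \cite{HZ}. Our first result shows that removability goes much further.

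\begin{theo}\label{null}
For each $n\geq3$ there is $K_0=K_0(n)>1$ with the following property. Let $K\leq K_0$, and let $E$ be a relatively closed subset of an open set $\Omega\subset\R^n$ with
$$\H^{n-1}(E)=0 .$$
Then every $K$-quasimeromorphic mapping of $\Omega\setminus E$ has a $K$-quasimeromorphic extension to $\Omega$. In particular, bounded $K$-quasiregular mappings extend quasiregularly.
\end{theo}

An $(n-1)$-dimensional disk is not removable for any $K>1$. Hence
$$d(n,K)=n-1\qquad\text{for }n\geq3,\quad1<K\leq K_0(n).$$
Thus the exponent $\frac n{K+1}$ is not sharp for small $K$ in any dimension $n\geq3$, and, unlike in the plane, the critical dimension is constant near $K=1$.

David \cite{D} proved that purely unrectifiable sets of finite length are removable for bounded analytic functions. This too has a counterpart in space.

\begin{theo}\label{unrect}
The conclusion of Theorem \ref{null} holds, with a possibly smaller $K_0(n)>1$, whenever $E$ is purely $(n-1)$-unrectifiable and has locally finite $\H^{n-1}$-measure.
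\end{theo}

Small dilatation has long been known to force rigidity in space. Nonconstant mappings with $K$ close to $1$ are locally injective \cite{Go}, \cite{MRV}, and so their isolated singularities are at worst poles \cite{Zo}, \cite{AM}. They are injective in uniform domains, by a theorem of Martio and Sarvas \cite{MS}, and close to M\"obius transformations in John domains, by a theorem of Reshetnyak \cite{Re}. In the last two results the admissible $K$ depends on the geometry of the domain. The complement of a set of zero $\H^{n-1}$-measure, or even of a countable compact set, need not be a John domain. We therefore need a stability estimate in which only the size of $E$ appears.

Let $\M^{n-1}(A)$ denote the infimum of $\sum r_j^{n-1}$ over all coverings of $A$ by balls of radii $r_j$. For a ball $B$ of radius $r$, let $B^*$ be the concentric closed ball of radius $10nr$.

\begin{theo}\label{stab}
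Let $n\geq3$. There are $K_0>1$ and $C$, depending only on $n$, such that the following holds for $1<K\leq K_0$. Let $B$ be a ball of radius $r$, let $\Omega\supset B^*$ be open, and let $E$ be compact. Suppose $f$ is $K$-quasimeromorphic in $\Omega\setminus E$ and nonconstant in each component. Then for some sense-preserving M\"obius transformation $M$,
$$\M^{n-1}\big(\{x\in B\setminus E:\ |M(f(x))-x|>C(K-1)\,r\}\big)\leq C\,\M^{n-1}(E\cap B^*).$$
\end{theo}

The proof is an induction on scales, in which a loss is balanced against a gain. We first show that a M\"obius approximation on balls where $E$ has small density passes to balls where the density is larger by a fixed factor. This multiplies the error by a constant. We then show that, on returning to the original density, the error can be reduced by any prescribed factor. The second step rests on a Liouville theorem for vector fields which are conformal outside a possibly dense family of balls, and this is where $n\geq3$ is essential.

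Some of the ideas have precedents. Gluing M\"obius approximations over a Whitney covering goes back to Reshetnyak \cite{Re}. Theorem \ref{linear} is a conformal relative of the piecewise rigidity theorem of Chambolle, Giacomini and Ponsiglione \cite{CGP}, and its use of segments that miss the defects follows Chambolle, Conti and Francfort \cite{CCF}. The induction on mass in Lemma \ref{box} is in the spirit of the extrapolation method for Carleson measures \cite{LM}.

Section 2 sets up the approximation by M\"obius transformations. The gain is proved in Section 3 and the loss is estimated in Section 4. Section 5 contains the proofs of the three theorems, and Section 6 discusses their sharpness.

\section{Approximation by M\"obius transformations}

From now on $n\geq3$, and $C,c$ denote positive constants depending only on $n$, unless we say otherwise. We write $\B$ for the unit ball, $AB$ for the ball concentric with $B$ and $A$ times as large, and $Mf$ for $M\circ f$. Let $\G$ be the group of sense-preserving M\"obius transformations of $\Rb$. Its Lie algebra consists of the {\it conformal Killing fields}
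$$a(x)=a_0+Ax+\lambda x+2(b\cdot x)x-|x|^2b,\qquad A^T=-A .$$
For the basic properties of quasiregular mappings see \cite{Ri1}. We shall use Reshetnyak's theorem for balls.

\begin{theo}[{\cite[Chapter 4, Theorem 4.1]{Re}; see also \cite{Zh}}]\label{resh}
If $0<\varepsilon\leq c$ and $f:B\to\R^n$ is a nonconstant $(1+\varepsilon)$-quasiregular mapping of a ball of radius $r$, then there is $M\in\G$ such that
$$\frac1r\sup_B|Mf-\id|+\Big(\frac1{|B|}\int_B|D(Mf)-I|^{2n}\Big)^{1/2n}\leq C\varepsilon .$$
\end{theo}

Fix a right-invariant Riemannian distance $d$ on $\G$. For $B=B(x,r)$ put $S_B(y)=(y-x)/r$ and
$$d_B(M,N)=d(S_BM,S_BN)=d(S_BMN^{-1}S_B^{-1},\id).$$
Left translations by elements of a compact set are uniformly Lipschitz for $d$. Hence
\begin{equation}\label{compare}
d_{B'}\leq C(A)\,d_B\qquad\text{if }B'\subset AB\text{ and }B\subset AB'.
\end{equation}
Moreover, if $d_B(M,N)\leq\eta\leq c(A)$, then $T=MN^{-1}$ satisfies
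\begin{equation}\label{close}
r^{-1}|T-\id|+|DT-I|\leq C(A)\,\eta\qquad\text{on }AB .
\end{equation}
The next lemma is a converse to (\ref{close}).

\begin{lem}\label{agree}
Let $B$ have radius $r$, and let $Y\subset AB$ be a set whose orthogonal projection to some hyperplane has outer measure at least $\gamma r^{n-1}$. Let $M,N\in\G$ and $0<\eta\leq c(A,\gamma)$. Suppose that for each $y\in Y$ there is $w\in\Rb$ with
$$|M(w)-y|\leq\eta r,\qquad|N(w)-y|\leq\eta r .$$
Then $d_B(M,N)\leq C(A,\gamma)\,\eta$.
\end{lem}
\begin{proof}
We may take $B=\B$ and fix the hyperplane. If the claim fails, there are sets $Y_j$, numbers $\eta_j\to0$ and $T_j=M_jN_j^{-1}$ with $d(T_j,\id)/\eta_j\to\infty$. After passing to a subsequence, the closures of $Y_j$ converge in the Hausdorff metric to a compact set $Y$. Its projection has measure at least $\gamma$, so $Y$ lies in no $(n-2)$-dimensional sphere or plane.

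Only the identity of $\G$ fixes $Y$ pointwise. Indeed, after two of the fixed points are moved to $0$ and $\infty$, such a map becomes a rotation, and a nontrivial rotation fixes a subspace of codimension at least two.

Each $y\in Y$ is the limit of points $p_j$ with $|T_jp_j-p_j|\leq2\eta_j$. Using three points of $Y$ we see that $(T_j)$ is relatively compact in $\G$. Every limit fixes $Y$, so $T_j\to\id$. Write $T_j=\exp(t_ja_j)$, where $\|a_j\|=1$, $t_j\to0$ and $\eta_j/t_j\to0$. Any limit $a$ of the $a_j$ vanishes on $Y$. Its flow then fixes $Y$, so $a=0$, a contradiction.
\end{proof}

\begin{lem}\label{tele}
Let $M_0,\dots,M_k\in\G$ satisfy $d_{B(y,2^{-j}r)}(M_j,M_{j+1})\leq\eta\leq c$ for $0\leq j<k$. If $|M_k(w)-y|\leq2^{-k}r$, then $|M_0(w)-M_k(w)|\leq C\eta r$.
\end{lem}
\begin{proof}
Put $p_j=M_j(w)$. If $|p_{j+1}-y|\leq2^{-j-1}r$, then (\ref{close}) gives $|p_j-p_{j+1}|\leq C\eta2^{-j}r$, and hence $|p_j-y|\leq2^{-j}r$. The claim follows by downward induction and summation.
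\end{proof}

Until the end of Section 4 we fix a set $\Omega\subset\R^n$, a compact set $E$ and a continuous mapping $f:\Omega\setminus E\to\Rb$. Put $c_0=4^{-n-1}$. We call $M\in\G$ an {\it $\eta$-chart} of a ball $B\subset\Omega$ of radius $r$ if
$$\big|\{y\in B\setminus E:\ |Mf(y)-y|\leq\eta r\}\big|\geq(1-c_0)|B| .$$
Two balls of radii $r,r'$ are {\it adjacent} if their intersection contains a ball of radius $\frac14\max(r,r')$. If $M,M'$ are $\eta$-charts of adjacent balls $B,B'$, the two sets in the definition have an intersection of measure at least $2c_0|B|$. So Lemma \ref{agree}, with $w=f(y)$, gives for $\eta\leq c$
\begin{equation}\label{adj}
d_B(M,M')\leq C\eta .
\end{equation}
By (\ref{compare}), the same holds for balls joined by a chain of boundedly many adjacent balls that have $\eta$-charts.

\begin{lem}\label{point}
Let $\eta\leq c$, let $M$ be an $\eta$-chart of a ball $B$ of radius $r$, and let $y\in B\setminus E$. If all the balls $B(y,2^{-j}r)$, $j\geq1$, have $\eta$-charts, then $|Mf(y)-y|\leq C\eta r$.
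\end{lem}
\begin{proof}
Let $M_j$ be these charts, and $M_0=M$. Choose $y_k\in B(y,2^{-k-1}r)\setminus E$ with $|M_kf(y_k)-y_k|\leq\eta2^{-k}r$. By (\ref{adj}) and Lemma \ref{tele}, $|Mf(y_k)-y_k|\leq C\eta r$. Now let $k\to\infty$.
\end{proof}

To start an induction on scales we use a truncated content. Fix $r_0>0$, and let $m(A)$ be the infimum of $\sum r_j^{n-1}$ over the coverings of $E\cap A$ by balls of radii $r_j\geq r_0$. A ball $B$ of radius $r$ is {\it $\theta$-light} if
$$B^*\subset\Omega\qquad\text{and}\qquad m(B^*)\leq\theta r^{n-1}.$$
When $\theta<1$, a $\theta$-light ball of radius at most $r_0$ satisfies $B^*\cap E=\emptyset$. The dilatation of $f$ will enter only through the following hypothesis.

\medskip
\noindent{\bf(H)} {\it Every ball $B$ of radius at most $r_0$ with $B^*\subset\Omega\setminus E$ has an $\varepsilon$-chart.}
\medskip

All these notions are invariant under similarities, provided $r_0$ is rescaled as well.

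\begin{lem}\label{cover}
Suppose $\B^*\subset\Omega$ and $m(\B^*)\leq\sigma$, where $\sigma>0$. Let $0<\theta\leq1$ and $0<\delta\leq\frac12$. There are countably many balls $B_i=B(x_i,r_i)$ with
$$\sum r_i^{n-1}\leq C\frac\sigma\theta,\qquad\sum r_i^n\leq C\Big(\sigma^{\frac n{n-1}}+\frac{\delta\sigma}\theta\Big),$$
such that every ball $B(x,r)$ with $|x|\leq5$ and $r\leq\delta$ is either $\theta$-light or contained in some $B_i$.
\end{lem}
\begin{proof}
Cover $E\cap\B^*$ by balls $U_j=B(z_j,\rho_j)$ with $\rho_j\geq r_0$ and $\sum\rho_j^{n-1}\leq2\sigma$. Put $\nu=\sum\rho_j^{n-1}\delta_{z_j}$. Suppose $B=B(x,r)$ is not $\theta$-light, and note that $B^*\subset\B^*$. If $B^*$ meets some $U_j$ with $\rho_j\geq r$, then $B\subset(10n+2)U_j$. Otherwise $\nu((10n+1)B)>\theta r^{n-1}$. Apply the $5r$-covering theorem to the balls $(10n+1)B$ of the second kind, and add the balls $(10n+2)U_j$.
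\end{proof}

\section{Almost conformal mappings off a family of balls}

In this section we show that the error of a chart can be reduced. The underlying linear result concerns the operator
$$Sv=\tfrac12(Dv+Dv^T)-\tfrac1n(\operatorname{div}v)\,I .$$

\begin{theo}\label{linear}
Let $v\in W^{1,1}(2\B;\R^n)$ be continuous, with $Sv$ bounded. Suppose $Sv=0$ a.e.\ outside the union of balls $B_i=B(x_i,r_i)$, and let $\sigma=\sum r_i^{n-1}$. Then there is a conformal Killing field $a$ such that
$$|\{x\in\B:\ v(x)\neq a(x)\}|\leq C\sigma .$$
\end{theo}

The balls may be dense, so the classical Liouville theorem cannot be applied anywhere. Instead we work with the rotation $\omega=\frac12(Dv-Dv^T)$, regarded as a $2$-form, along lines that miss the balls.

\begin{proof}
We may assume that $\sigma$ is small and $|Sv|\leq1$. Call a line {\it clear} if it meets no ball $2B_i$, and call a pair of points clear if the line through them is. We use the Blaschke--Petkantschin formula
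\begin{equation}\label{bp}
dx\,dy=c\,|x-y|^{n-1}\,d\H^1(x)\,d\H^1(y)\,d\ell,\qquad x,y\in\ell,
\end{equation}
where $d\ell$ is the invariant measure on lines. It shows that the pairs in $\B\times\B$ which are not clear have measure at most $C\sigma$.

\smallskip
{\bf Step 1.} We claim that for a.e.\ clear pair in $\B\times\B$,
\begin{equation}\label{wedge}
(\omega(x)-\omega(y))\wedge(x-y)=0 .
\end{equation}
Equivalently, $\omega(x)-\omega(y)$ vanishes on the hyperplane $(x-y)^\perp$.

Let $v_t$ be a standard mollification of $v$ at scale $t$. Write $\omega_t$ for its rotation, and $h=Sv_t$. In any orthonormal coordinates, and for three distinct indices $i,j,k$, direct differentiation gives
$$\partial_k(\omega_t)_{ij}=\partial_jh_{ik}-\partial_ih_{jk}.$$
Taking the $k$-th axis along $x-y$, we obtain
$$\big|(\omega_t(x)-\omega_t(y))|_{(x-y)^\perp}\big|\leq C\int_{[x,y]}|Dh|\,d\H^1 .$$
If $z\notin2B_i$ and $B_i$ meets $B(z,t)$, then $r_i\leq t$ and $z\in B(x_i,2t)$. So on a clear line $|Dh|\leq CF_t$ in $\B$, where
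$$F_t=t^{-n-1}\sum_{r_i\leq t}r_i^n\chi_{B(x_i,2t)},\qquad\int F_t\leq C\sum_{r_i\leq t}r_i^{n-1}\longrightarrow0\quad\text{as }t\to0 .$$
By (\ref{bp}), the integral of $\int_{[x,y]}F_t$ over $\B\times\B$ is at most $C\int F_t$. Hence $\int_{[x,y]}F_t\to0$ for a.e.\ pair, along a sequence $t\to0$. Since $\omega_t\to\omega$ a.e., (\ref{wedge}) follows.

\smallskip
{\bf Step 2.} By Fubini's theorem we can choose three non-collinear points $p_1,p_2,p_3\in\B$ such that
$$(\omega(z)-\omega(p_j))\wedge(z-p_j)=0,\qquad j=1,2,3,$$
for all $z$ in a set $Z\subset\B$ with $|\B\setminus Z|\leq C\sigma$. A $2$-form is determined by its exterior products with three linearly independent vectors. So by Cramer's rule $\omega=R$ a.e.\ on $Z$, where $R$ is a rational function of $z$. Since $\sigma$ is small, $R$ satisfies (\ref{wedge}) on a set of pairs of positive measure, and therefore identically.

Differentiating this identity twice in $x$, and then varying $y$, gives $\partial_i\partial_jR(x)\wedge y=0$ for all $y$. As $n\geq3$, the function $R$ is affine. Thus $R(x)=R(0)+L(x)$, with $L$ linear and $L(x)\wedge x=0$. Then $L(e_k)=b^k\wedge e_k$ for some vectors $b^k$, and polarization gives $(b^j-b^k)\wedge e_j\wedge e_k=0$. So the $i$-th coordinate of $b^k$ is the same for all $k\neq i$, and $L(x)=b\wedge x$ for a single vector $b$.

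It follows that $R$ is the rotation of a conformal Killing field. Subtracting this field from $v$, we may assume that $\omega=0$ a.e.\ on $Z$.

\smallskip
{\bf Step 3.} If $\omega(y)\neq0$, the points $x$ with $\omega(y)\wedge(x-y)=0$ form a proper affine subspace. So by (\ref{wedge}), for a.e.\ clear pair, $\omega(x)=0$ implies $\omega(y)=0$. By (\ref{bp}), for a.e.\ clear pair with $x\in Z$ we then have $\omega=0$ and $Sv=0$ a.e.\ on the segment $[x,y]$. On this segment $Dv$ is a multiple of the identity. Since $v$ is absolutely continuous on almost every line,
\begin{equation}\label{par}
v(y)-v(x)\ \text{ is a multiple of }\ y-x
\end{equation}
for all pairs in $\B\times\B$ outside a set of measure $C\sigma$.

Choose $p\neq q$ such that (\ref{par}) holds for $(p,q)$, and also for $(p,z)$ and $(q,z)$ whenever $z\in\B$ lies outside a set of measure $C\sigma$. If such a $z$ is not collinear with $p$ and $q$, the three factors of proportionality must coincide. Hence $v(z)=v(p)+\lambda(z-p)$, with $\lambda$ independent of $z$.
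\end{proof}

Fix $\sigma_0=\sigma_0(n)>0$ such that $C\sigma_0\leq\frac12c_0|\B|$, where $C$ is the constant in Theorem \ref{linear}.

\begin{coro}\label{nonlinear}
For every $\tau>0$ there is $\kappa=\kappa(n,\tau)>0$ with the following property. Let $0<\eta\leq\kappa$, and let $g:5\B\to\R^n$ be nonconstant and $(1+\eta)$-quasiregular. Suppose that $|Dg|^n\leq(1+\kappa\eta)J_g$ a.e.\ outside a union of balls with $\sum r_i^{n-1}\leq\sigma_0$. Then there is $\Phi\in\G$ such that $|\Phi g-\id|\leq\tau\eta$ in $\B$, outside a set of measure $\frac12c_0|\B|$.
\end{coro}
\begin{proof}
Suppose $g_j$ are counterexamples with $\eta_j\leq\kappa_j\to0$, and let $H_j$ be the unions of the corresponding balls. By Theorem \ref{resh} there are $\Phi_j\in\G$ with $\Phi_jg_j=\id+\eta_jv_j$, where $(v_j)$ is bounded in $W^{1,2n}(5\B)$. Passing to a subsequence, $v_j\to v$ weakly in this space and uniformly.

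If $|I+A|^n\leq(1+\delta)\det(I+A)$, then the trace-free symmetric part of $A$ has norm at most $C(\delta+|A|^2)$. For $|A|\leq\frac12$ this follows by expanding $(I+A)^T(I+A)$, and otherwise it is trivial. Thus
$$|Sv_j|\leq C\big(\chi_{H_j}+\kappa_j+\eta_j|Dv_j|^2\big).$$

Discard the balls that miss $5\B$ and arrange the others by decreasing radius, allowing radius zero. By a diagonal argument we may assume that each center and each radius converges. Since
$$\sum_{i>k}r_i^n\leq\sigma_0(\sigma_0/k)^{1/(n-1)}$$
uniformly in $j$, we have $\chi_{H_j}\to\chi_H$ in $L^1$. Here $H$ is the union of the limit balls, which again satisfy $\sum r_i^{n-1}\leq\sigma_0$. Therefore $|Sv|\leq C\chi_H$.

By Theorem \ref{linear}, $v$ equals a conformal Killing field $a$ in $\B$, outside a set of measure $\frac12c_0|\B|$. On the set where $v=a$,
$$\exp(-\eta_ja)\,\Phi_jg_j-\id=\eta_j(v_j-a)+O(\eta_j^2)=o(\eta_j)$$
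uniformly. This is a contradiction.
\end{proof}

\begin{prop}\label{gain}
There is $\Lambda=\Lambda(n)\geq1$, and for each $\tau>0$ there is $c_\tau>0$, such that the following holds. Assume (H), and let $0<\Lambda\theta<1$, $\eta\leq c_\tau$ and $0<\varepsilon\leq c_\tau\eta$. Let $B$ be a $\theta$-light ball of radius $r$. If all $\Lambda\theta$-light balls of radius at most $r/2$ have $\eta$-charts, then $B$ has a $\tau\eta$-chart.
\end{prop}
\begin{proof}
We may take $B=\B$. The plan is to glue the charts into a mapping $g$ to which Corollary \ref{nonlinear} applies.

By Lemma \ref{cover} there are balls $B_i=B(x_i,r_i)$, with $\sum r_i^{n-1}\leq C/\Lambda$, such that every ball $B(x,t)$ with $|x|\leq5$ and $t\leq\frac12$ is either $\Lambda\theta$-light or contained in some $B_i$. Put $H=\bigcup201B_i$. Fix $\Lambda$ so large that
$$r_i\leq\tfrac14,\qquad\sum(201r_i)^{n-1}\leq\sigma_0,\qquad|H|\leq\tfrac12c_0|\B| .$$
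Let $s_0=\min(r_0,\frac14)$ and
$$s(x)=\max\Big\{s_0,\ \sup_i\big(2r_i-\tfrac1{100}|x-x_i|\big)\Big\}.$$
This function is $\frac1{100}$-Lipschitz, is at most $\frac12$, and exceeds $r_i$ on $B_i$. Hence $B(x,t)$ is $\Lambda\theta$-light whenever $|x|\leq5$ and $s(x)\leq t\leq\frac12$.

Choose a maximal family of points $y_k\in5\B$, $k\geq1$, for which the balls $B(y_k,s_k/40)$ are disjoint, where $s_k=s(y_k)$. The balls $B(y_k,s_k/10)$ cover $5\B$. Put $D_k=B(y_k,s_k)$. There is a smooth partition of unity $(\psi_k)$ on $5\B$, of bounded overlap, with $\operatorname{supp}\psi_k\subset\frac15D_k$ and $|\nabla\psi_k|\leq C/s_k$. If the supports of $\psi_k$ and $\psi_l$ meet, then $D_k$ and $D_l$ are adjacent.

Let $M_k$ be an $\eta$-chart of $D_k$. When $s_k=s_0$ we have $D_k^*\cap E=\emptyset$, and by (H) we may take $M_k$ to be an $\varepsilon$-chart. Let $M$ be an $\eta$-chart of $\frac12\B$, and set $T_k=MM_k^{-1}$.

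Given $p\in D_k$, apply Lemma \ref{tele} to $w=M_k^{-1}(p)$ and the charts of the balls $2^jD_k$, up to a radius in $(\frac14,\frac12]$. Then pass to $\frac12\B$ by a bounded chain of adjacent balls. This gives
\begin{equation}\label{Tk}
|T_k-\id|\leq C\eta\qquad\text{on }D_k .
\end{equation}
In particular $T_k$ has no pole in $D_k$. With $\lambda_k=|DT_k(y_k)|$, it follows that on $\frac12D_k$
\begin{equation}\label{DTk}
c\lambda_k\leq|DT_k|\leq C\lambda_k,\qquad|D^2T_k|\leq C\lambda_k/s_k,\qquad\lambda_ks_k\leq C .
\end{equation}

Define $g=\sum\psi_kT_k$ on $5\B$. Suppose $x$ lies in the supports of $\psi_k$ and $\psi_l$. Since $T_l=T_k\circ M_kM_l^{-1}$, the estimates (\ref{close}), (\ref{adj}) and (\ref{DTk}) give
$$s_k^{-1}|T_l(x)-T_k(x)|+|DT_l(x)-DT_k(x)|\leq C\eta\lambda_k .$$
As $\sum\nabla\psi_l=0$, we obtain $|Dg(x)-DT_k(x)|\leq C\eta\lambda_k$. So $g$ is $(1+C\eta)$-quasiregular, and $|g-\id|\leq C\eta$ by (\ref{Tk}).

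If $s_l>s_0$, there is $i$ with $|y_l-x_i|<200r_i$ and $s_l<4r_i$, so that $\operatorname{supp}\psi_l\subset H$. Thus at a point $x\notin H$ only $\varepsilon$-charts occur, and
$$|Dg(x)|^n\leq(1+C\varepsilon)J_g(x).$$
At such a point, (H) and Lemma \ref{point} also give $|M_lf(x)-x|\leq C\varepsilon s_0$ whenever $\psi_l(x)\neq0$. Applying $T_l$ and using (\ref{DTk}), we conclude that
\begin{equation}\label{fg}
|Mf-g|\leq C\varepsilon\qquad\text{on }5\B\setminus H .
\end{equation}

Let $0<\tau'<1$. If $c_\tau$ is small enough in terms of $\tau'$, Corollary \ref{nonlinear} provides $\Phi\in\G$ with $|\Phi g-\id|\leq C\tau'\eta$ in $\B$, outside a set of measure $\frac12c_0|\B|$. Lemma \ref{agree}, with $w=g(y)$, shows that $d_\B(\Phi,\id)\leq C\eta$. Hence $\Phi$ is $2$-Lipschitz on $2\B$. By (\ref{fg}),
$$|\Phi Mf-\id|\leq C\tau'\eta+C\varepsilon$$
in $\B$, outside a set of measure $c_0|\B|$. It remains to choose first $\tau'$, and then $c_\tau$, small.
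\end{proof}

\section{Crossing sets of bounded density}

To apply Proposition \ref{gain} we need charts on balls of larger density. In such a ball, the small balls which are not light may form walls that separate it. The next result says that these walls can be crossed.

\begin{prop}\label{loss}
For every $\Lambda\geq1$ there are $\theta\in(0,1/\Lambda)$, $\eta_*>0$ and $C_*\geq1$, depending only on $n$ and $\Lambda$, with the following property. Let $0<\eta\leq\eta_*$, and let $B$ be a $\Lambda\theta$-light ball of radius $r$. If all $\theta$-light balls of radius at most $r/2$ have $\eta$-charts, then $B$ has a $C_*\eta$-chart.
\end{prop}

We take $B=\B$ and begin with some notation. Since $m(\B^*)\leq\Lambda\theta$, the set $E\cap\B^*$ is covered by a finite family $\U$ of disjoint half-open dyadic cubes, with sides $\ell(U)\geq r_0$ and
\begin{equation}\label{total}
\sum_{U\in\U}\ell(U)^{n-1}\leq C_1\Lambda\theta,\qquad C_1=C_1(n).
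\end{equation}
A {\it box} of width $s\leq1$ is a row of consecutive dyadic cubes of side $s$ in $Q_0=[-1,1)^n$, running in a coordinate direction. We think of this direction as vertical. The density of a box $\Gamma$ is
$$D(\Gamma)=s^{1-n}\sum_{U\in\U,\ U\cap\Gamma\neq\emptyset}\ell(U)^{n-1}.$$
If $D(\Gamma)<1$, all cubes in this sum have side less than $s$. In that case $D(\Gamma)$ is the sum of the densities of the cubes of $\Gamma$. It is also the mean of the densities of the $2^{n-1}$ boxes in $\Gamma$ that have the same height and half the width.

For a dyadic cube $P$ of side $s$, let $B_P$ be the concentric ball of radius $s/(100n)$, and write $d_P=d_{B_P}$. Whenever $B_P$ is $\theta$-light, fix an $\eta$-chart $M_P$ of it. Put
$$a_0=n^{-(n-1)/2}(200n)^{1-n}\,\theta,\qquad a_k=(5/4)^ka_0 .$$
If $\Gamma$ has width $s$ and $D(\Gamma)\leq a_0$, then every ball $B'$ with $B'^*\subset\Gamma$ and radius at least $s/(200n)$ is $\theta$-light. In particular, a bounded chain of adjacent balls shows that
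\begin{equation}\label{child}
d_P(M_P,M_{P'})\leq C\eta\qquad\text{if }D(P)\leq a_0\text{ and }P'\text{ is a dyadic child of }P .
\end{equation}

\begin{lem}\label{box}
For $k\geq0$ and $L\geq1$ there are $b_k\in(0,\frac14]$, depending only on $n,k$, and $C_{k,L}$, depending only on $n,k,L$, with the following property. Assume $2a_k<1$ and $C_{k,L}\eta\leq1$. Let $\Gamma$ be a box of at most $L$ cubes with $D(\Gamma)\leq a_k$, whose end cubes $P^+,P^-$ have density at most $b_ka_0$. Then
$$d_{P^+}(M_{P^+},M_{P^-})\leq C_{k,L}\,\eta .$$
\end{lem}
\begin{proof}
For $k=0$ take $b_0=\frac14$ and use a chain of balls along the axis of $\Gamma$. Assume the lemma for $k$ and all $L$. In the rest of the proof, constants may depend on $k$ and $L$.

Call a cube {\it fair} if its density is at most $b_ka_0$, and {\it thin} if its density is at most $2^{1-n}b_ka_0$. Thin cubes and their children are fair. There is an integer $N=N(n,k)$ such that a box of density at most $\frac32a_k<1$ contains at most $N$ cubes that are not thin. Choose $q$ with $2^q\geq2N+3$, and set $b_{k+1}=2^{-q(n-1)}b_k$.

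Let $\Gamma$ satisfy the hypotheses for $k+1$. Let $s$ be its width and $P^+$ its top cube; we may assume $P^+\neq P^-$. Call a vertical line through $\Gamma$ {\it regular} if every box in $\Gamma$ which has the full height of $\Gamma$ and meets the line has density at most $\frac32a_k$. We have $D(\Gamma)\leq\frac54a_k$. By the mean value property above and the usual stopping time argument, the regular lines occupy at least $\frac16$ of the base of $\Gamma$.

Fix a regular line $\ell$. For $j\geq0$, let $\Gamma_j$ be the box of full height and width $s_j=2^{-q-j}s$ that meets $\ell$. We construct fair cubes $P_j^+$ and $P_j^-$ of $\Gamma_j$, the first above the second. They will leave at least $2N+2$ cubes of $\Gamma_j$ above $P_j^+$, and at least as many below $P_j^-$.

Let $P_0^+$ be the lowest cube of $\Gamma_0$ in $P^+$, and $P_0^-$ the highest one in $P^-$. By the choice of $b_{k+1}$, the descendants of $P^\pm$ in the first $q$ generations are fair. So (\ref{child}) gives
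\begin{equation}\label{start}
d_{P^\pm}(M_{P^\pm},M_{P_0^\pm})\leq C\eta .
\end{equation}

Suppose $P_j^\pm$ have been chosen. If the box with these ends has density at most $a_k$, we stop. Otherwise take a median cube $R$ of $\Gamma_j$, that is, a cube such that the parts of $\Gamma_j$ strictly above and strictly below it each have density at most $\frac34a_k$. The cube $R$ lies strictly between $P_j^-$ and $P_j^+$. For if it did not, the box with these ends would lie in one of the two parts together with at most one fair cube, and its density would be at most $\frac34a_k+\frac14a_0\leq a_k$.

Choose a thin cube $T^+$ among the $N+1$ cubes immediately above $R$, and a thin cube $T^-$ among the $N+1$ cubes immediately below it. Let $P_{j+1}^\pm$ be a child of $T^\pm$ in $\Gamma_{j+1}$. At least $N+2$ cubes of $\Gamma_j$ lie above $T^+$, and likewise below $T^-$, so the required margins are preserved.

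The box with ends $P_j^+$ and $T^+$ lies strictly above $R$, so its density is at most $a_k$. Its ends are fair, and it has at most $L'=2^qL+4N+6$ cubes. The same holds below $R$. The induction hypothesis and (\ref{child}) now give
\begin{equation}\label{step}
d_{P_j^\pm}(M_{P_j^\pm},M_{P_{j+1}^\pm})\leq C\eta .
\end{equation}

The construction stops at some step $J$, because $D(\Gamma_j)<1$ forces $D(\Gamma_j)=0$ once $s_j<r_0$. The box with ends $P_J^\pm$ has at most $L'$ cubes, and the induction hypothesis gives
\begin{equation}\label{stop}
d_{P_J^+}(M_{P_J^+},M_{P_J^-})\leq C\eta .
\end{equation}

Take $y\in\ell\cap P_J^+$ and put $w=M_{P_J^+}^{-1}(y)$. All the cubes $P_j^\pm$ lie within distance $Cs_j$ of $y$. By (\ref{compare}) and (\ref{start})--(\ref{stop}), Lemma \ref{tele} applies to each of the sequences
$$M_{P^+},M_{P_0^+},\dots,M_{P_J^+}\qquad\text{and}\qquad M_{P^-},M_{P_0^-},\dots,M_{P_J^-},M_{P_J^+}.$$
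It yields
$$|M_{P^+}(w)-y|\leq C\eta s,\qquad|M_{P^-}(w)-y|\leq C\eta s ,$$
with constants independent of $J$. We have found such a point $y\in\Gamma$ on every regular line. Lemma \ref{agree} completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loss}]
Let $\gamma=\gamma(n)>0$ be small. Choose $k$ with $C_1\Lambda\theta\leq\gamma a_k$. Then choose a dyadic number $\delta\leq1/(2n)$ with $C_1\Lambda\theta\delta\leq\gamma b_ka_0$ and $\Lambda\delta\leq\gamma$. Since $a_0/\theta$ depends only on $n$, neither choice depends on $\theta$. Finally take $\theta$ so small that
\begin{equation}\label{small}
2a_k<1,\qquad C_1\Lambda\theta<\delta^{n-1},\qquad\Lambda\theta\leq\gamma .
\end{equation}
All cubes of $\U$ then have side less than $\delta$.

Divide $Q_0$ into cubes of side $\delta$. By (\ref{total}), at most a proportion $\gamma$ of them have density greater than $b_ka_0$. In each coordinate direction, at most a proportion $\gamma$ of the complete rows have density greater than $a_k$.

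Pick two of the cubes, $P$ and $P'$, uniformly and independently, and pass from one to the other by changing one coordinate at a time. The $n+1$ cubes and the $n$ rows so obtained are each uniformly distributed. So with probability at least $1-(2n+1)\gamma$, Lemma \ref{box} applies at every step, and
\begin{equation}\label{most}
d_\B(M_P,M_{P'})\leq C(\Lambda)\,\eta .
\end{equation}
Fix $P$ such that (\ref{most}) holds for all but a proportion $(2n+1)\gamma$ of the cubes $P'$.

Put $\theta'=(100n^2)^{1-n}\theta$. By Lemma \ref{cover}, for all $y\in\B$ outside a set of measure $C\gamma$, the following two conditions hold: the cube $P'$ containing $y$ satisfies (\ref{most}), and every ball $B(y,t)$ with $t\leq n\delta$ is $\theta'$-light. In particular $y\notin E$. For $x\in P'$ and $\delta/(100n)\leq t\leq\delta$ we have $B(x,t)^*\subset B(y,n\delta)^*$, so $B(x,t)$ is $\theta$-light. Hence $B_{P'}$ is joined to $B(y,\delta)$ by a bounded chain of adjacent balls with $\eta$-charts. Lemma \ref{point}, (\ref{most}) and (\ref{close}) now give
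$$|M_Pf(y)-y|\leq C(\Lambda)\,\eta .$$
If $\gamma$ is small enough, $M_P$ is the required chart.
\end{proof}

For Theorem \ref{unrect} we need a variant in which the density is not assumed small.

\begin{coro}\label{variant}
Suppose $\mu=\H^{n-1}|_E$ is finite, and that the projections of $E$ to the $n$ coordinate hyperplanes have measure zero. Define light balls with $\mu$ in place of $m$. Then the conclusion of Proposition \ref{loss} holds for every $\theta>0$ and $\Lambda\geq1$, with $\eta_*$ and $C_*$ depending only on $n$ and $\Lambda$.
\end{coro}
\begin{proof}
Repeat the proof with $D(\Gamma)=s^{1-n}\mu(\Gamma)$. The smallness conditions (\ref{small}) were used for three purposes, and none of them now requires it.

First, the additivity and the mean value property of $D$ hold because $\mu$ is a measure. Second, to ensure that the construction in Lemma \ref{box} stops, we discard the null set of vertical lines that meet $E$. For any other line, $\Gamma_j$ misses the compact set $E$ when $j$ is large. Third, in Lemma \ref{cover} only balls of the second kind occur, with $\nu=\mu|_{\B^*}$. So the term $\sigma^{n/(n-1)}$ and the restriction $\theta\leq1$ disappear.
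\end{proof}

\section{Painlev\'e theorems in space}

We can now carry out the induction on scales.

\begin{proof}[Proof of Theorem \ref{stab}]
Let $B=\B$. Take $\Lambda$ from Proposition \ref{gain}, and then $\theta,\eta_*,C_*$ from Proposition \ref{loss}. Put $\tau=1/C_*$. We may assume $\M^{n-1}(E\cap\B^*)<\theta$, since otherwise the estimate is trivial.

Let $\M^{n-1}(E\cap\B^*)<\sigma<\theta$. Cover $E\cap\B^*$ by finitely many open balls with $\sum r_j^{n-1}<\sigma$, and let $F$ be a compact neighborhood of $E\cap\B^*$ contained in their union. We apply Sections 2--4 with $\B^*$ and $F$ in the roles of $\Omega$ and $E$.

On $\B^*\setminus F$ the mapping $f$ is uniformly continuous for the spherical metric. Choose $r_0\leq\min r_j$ so small that $f$ maps each ball of radius at most $r_0$ in this set into a hemisphere. Then $m(\B^*)<\sigma$. After a rotation of the sphere, Theorem \ref{resh} shows that (H) holds with $\varepsilon=C(K-1)$. Put $\eta=\max(1,1/c_\tau)\,\varepsilon$, and let $K_0$ be so close to $1$ that $\eta\leq\eta_*$ and $C_*\eta\leq c_\tau$.

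We claim that every $\theta$-light ball has an $\eta$-chart. For radii at most $r_0$ this follows from (H). Suppose it is true for radii at most $R$. By Proposition \ref{loss}, all $\Lambda\theta$-light balls of radius at most $2R$ have $C_*\eta$-charts. By Proposition \ref{gain}, all $\theta$-light balls of radius at most $4R$ then have $\eta$-charts, as $\tau C_*=1$. The claim follows.

In particular $\B$ has an $\eta$-chart $M_\sigma$. By Lemma \ref{cover}, for $y\in\B$ outside a set of content $C\sigma$, all the balls $B(y,2^{-j})$, $j\geq1$, are $\theta$-light. Such a point is not in $F$, and Lemma \ref{point} gives $|M_\sigma f(y)-y|\leq C\eta$.

Finally, by Lemma \ref{agree} the transformations $M_\sigma$ obtained for different $\sigma$ are within $d_\B$-distance $C\eta$ of each other. By (\ref{close}) we may use one of them for all $\sigma$, and then let $\sigma$ decrease to $\M^{n-1}(E\cap\B^*)$.
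\end{proof}

Approximation on all balls is enough to remove the singular set.

\begin{lem}\label{remove}
Let $E$ be relatively closed in an open set $\Omega$, and suppose its projections to the coordinate hyperplanes have measure zero. Let $f$ be $K$-quasimeromorphic in $\Omega\setminus E$. Suppose that for every ball $B$ with $2B^*\subset\Omega$ there is $M_B\in\G$ with
$$|M_Bf-\id|\leq r/10\qquad\text{a.e. in }B,$$
where $r$ is the radius of $B$. Then $f$ extends $K$-quasimeromorphically to $\Omega$.
\end{lem}
\begin{proof}
By continuity the inequality holds everywhere in $B\setminus E$. Let $10B_0^*\subset\Omega$. For distinct points $y,y'\in B_0\setminus E$, the inequality for the ball $B(y,2|y-y'|)$ shows that $f(y)\neq f(y')$. Thus $g=M_{B_0}f$ is bounded and injective on $B_0\setminus E$, and
$$\int_{B_0\setminus E}|Dg|^n\leq K\int_{B_0\setminus E}J_g\leq K\,|g(B_0\setminus E)|<\infty .$$
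Almost every line parallel to a coordinate axis misses $E$. Hence $g\in W^{1,n}(B_0)$, and $g$ satisfies (\ref{dist}) a.e. Such a mapping has a continuous representative \cite{Ri1}, and composing it with $M_{B_0}^{-1}$ gives the extension.
\end{proof}

Theorems \ref{null} and \ref{unrect} are local, so we may suppose that $\Omega$ is a ball. If $E$ has null projections as in the lemma, then $\Omega\setminus E$ is connected, because the characteristic function of a component has zero distributional gradient in $\Omega$. We may therefore assume that $f$ is nonconstant on every ball in $\Omega\setminus E$.

\begin{proof}[Proof of Theorem \ref{null}]
The projections of $E$ have measure zero, and $\M^{n-1}(E)=0$. Choose $K_0>1$ as in Theorem \ref{stab} and with $C(K_0-1)\leq\frac1{10}$. Applying that theorem to the compact sets $E\cap2B^*$ verifies the hypothesis of Lemma \ref{remove}.
\end{proof}

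\begin{proof}[Proof of Theorem \ref{unrect}]
By the Besicovitch--Federer theorem \cite[Theorem 18.1]{M}, we can choose coordinates in which the $n$ projections of $E$ have measure zero. Put $\varepsilon=K_0-1$. By Lemma \ref{remove} and scaling, it suffices to assume $2\B^*\subset\Omega$ and to find $M\in\G$ with $|Mf-\id|\leq C\varepsilon$ a.e.\ in $\B$. We replace $\Omega$ by the interior of $2\B^*$ and $E$ by $E\cap2\B^*$. Then $\mu=\H^{n-1}|_E$ is finite.

\smallskip
{\bf Step 1.} By the upper density theorem \cite[Theorem 6.2]{M}, there is $\Lambda_0=\Lambda_0(n)$ such that the sets
$$E_t=\{x\in E:\ \mu(B(x,21nt))>\Lambda_0t^{n-1}\}$$
satisfy $\mu(E_t)\to0$ as $t\to0$. By Theorem \ref{stab}, there is $\theta=\theta(n)>0$ such that every ball of radius $r$ with $B^*\subset\Omega$ and $\mu(B^*)\leq\theta r^{n-1}$ has a $C\varepsilon$-chart. By Corollary \ref{variant}, the same is true, with a larger $C$, when $\mu(B^*)\leq\Lambda_0r^{n-1}$.

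For small $t$, consider the points $z\in t\mathbb Z^n\cap\frac32\B^*$ and the balls $B_z=B(z,t)$. Call $z$ {\it heavy} if $\mu(B_z^*)>\Lambda_0t^{n-1}$. In that case $E\cap B_z^*\subset E_t$, so the number of heavy points is at most $Ct^{1-n}\mu(E_t)$. Let $F_t$ be the union of the closed grid cubes that have a heavy vertex. Then $\M^{n-1}(F_t)\to0$. For every $z$ which is not heavy, fix a $C\varepsilon$-chart $M_z$ of $B_z$.

\smallskip
{\bf Step 2.} We interpolate between these charts. If $d_{B_z}(M,N)$ is small, join $M$ to $N$ by the path $\exp(ua)M$, $0\leq u\leq1$. Here $a$ is the logarithm of $NM^{-1}$ that is small after conjugation by $S_{B_z}$. This path is the same for all neighboring choices of $z$.

On a grid cube with no heavy vertex, the charts at the vertices are $C\varepsilon$-close by (\ref{adj}). Interpolate them in this way, successively in the variables $x_1,\dots,x_n$. On a face of the cube the result depends only on the vertices of that face. We obtain a continuous function $x\mapsto N_x\in\G$ such that $N_z=M_z$ at the vertices and
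$$d_{B_z}(N_x,N_{x'})\leq C\varepsilon\,|x-x'|/t$$
on each such cube with vertex $z$. Define $g_t(x)=N_x^{-1}(x)$. On these cubes $M_zg_t-\id$ is bounded by $C\varepsilon t$ and is $C\varepsilon$-Lipschitz. So $g_t$ is $(1+C\varepsilon)$-quasimeromorphic, and nowhere locally constant, outside $F_t$ in a neighborhood of $\B^*$.

Moreover, $g_t(y)\to f(y)$ for every $y\in\B\setminus E$. To see this, let $t$ be small and let $z$ be a vertex of the cube containing $y$. Theorem \ref{resh} gives $N\in\G$ with $|Nf-\id|\leq C\varepsilon t$ on $B(z,nt)$. Then $N$ is a $C\varepsilon$-chart of $B_z$, and so $|Ng_t(y)-y|\leq C\varepsilon t$ by (\ref{adj}). A degree argument now shows that $g_t(y)\in f(B(z,nt))$.

\smallskip
{\bf Step 3.} Apply Theorem \ref{stab} to $g_t$ and $F_t$. We get $\Phi_t\in\G$ with $|\Phi_tg_t-\id|\leq C\varepsilon$ in $\B$, outside a set whose measure tends to zero. Along a suitable sequence $t\to0$, almost every $y\in\B\setminus E$ satisfies this inequality for all small $t$. Choose three such points at mutual distances greater than $\frac12$ and with distinct images under $f$; this is possible because $f$ is discrete. These points show that $(\Phi_t)$ is relatively compact in $\G$. Any limit $M$ satisfies $|Mf-\id|\leq C\varepsilon$ a.e.\ in $\B$.
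\end{proof}

\section{Sharpness}

Let $E$ be the closed unit disk in the hyperplane $\{x_n=0\}$. For small $\tau>0$, define
$$f(x)=x+\tau\,\operatorname{sign}(x_n)\max(1-|x|,0)\,e_n,\qquad x\in2\B\setminus E .$$
This mapping is bounded and locally Lipschitz, and $|Df-I|\leq\tau$. So it is $(1+C\tau)$-quasiregular, but it jumps across $E$. Thus $E$ is not removable for any $K>1$, and unrectifiability cannot be dropped from Theorem \ref{unrect}. Together with Theorem \ref{null}, this determines the critical dimension.

\begin{coro}
If $n\geq3$ and $1<K\leq K_0(n)$, then $d(n,K)=n-1$.
\end{coro}

The factor $K-1$ in Theorem \ref{stab} is of the right order, as linear mappings show already for $E=\emptyset$. Theorem \ref{null} fails for $n=2$ and every $K>1$, even for bounded mappings \cite{A}. The restriction on $K$ cannot be removed either, by Rickman's examples in $\R^3$ \cite{Ri2}. Our proof uses compactness and gives no numerical value for $K_0$.

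\begin{quest}
What is the supremum of those $K$ for which $d(n,K)=n-1$? Does Theorem \ref{unrect} remain true for purely unrectifiable sets of $\sigma$-finite $\H^{n-1}$-measure?
\end{quest}

\end{document}
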